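\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\newtheorem{Que}[equation]{Question}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\numberwithin{equation}{section}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tf}{\operatorname{tf}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}

\begin{document}

\title{Rigidity of the slow Lyapunov exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Riemannian metric which is $C^2$-close to a complex, quaternionic or Cayley hyperbolic metric on a closed manifold is homothetic to it as soon as the slow Lyapunov exponents of its Liouville measure, or of any one equilibrium state, coincide. This answers two questions of Butler. In the complex case we also obtain a global characterization, with no assumption on the topology.
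\end{abstract}

\maketitle

\section{Introduction}
By Mostow's theorem \cite{Mos}, a closed manifold of dimension at least three carries, up to homothety, at most one locally symmetric metric of negative curvature. One would like to recognize this metric from as little dynamical information as possible. In this paper the information is a finite list of numbers: the Lyapunov exponents of the Liouville measure, that is, the growth rates of the Jacobi fields along a typical geodesic. We are concerned with the following question of Butler \cite[Question 1.6]{B2}.

\begin{Que}\label{question}
Let $\mathbf g_0$ be a locally symmetric metric of nonconstant negative curvature on a closed manifold, and let $\mathbf g$ be $C^2$-close to $\mathbf g_0$. If the two Liouville measures have the same Lyapunov exponents, is $\mathbf g$ isometric to $\mathbf g_0$?
\end{Que}

In constant curvature the answer is known: a strictly $1/4$-pinched metric whose positive Liouville exponents are all equal is real hyperbolic \cite[Theorem 1.2]{B1}. There are analogous theorems for automorphisms of tori \cite{SY,GKS} and, with the exponents of all periodic orbits, of nilmanifolds \cite{DeW}. In nonconstant curvature, Butler obtained a positive answer when the Liouville measure is replaced by a special equilibrium state, his \emph{horizontal measure} \cite[Theorem 1.5]{B2}. For other measures his results need an additional regularity assumption, which we recall below. The recently announced proof of Katok's entropy conjecture \cite{OA} concerns a different hypothesis: Question \ref{question} prescribes the entropy of the Liouville measure, but not the topological entropy.

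\smallskip

Let us fix some notation. Let $M$ be a closed, connected $n$-manifold with a $C^\infty$ metric of negative sectional curvature. Its geodesic flow $g_t$ on $T^1M$ is Anosov. We write $E^s,E^u$ for the strong stable and unstable bundles, and $W^s,W^u$ for their leaves, which project diffeomorphically onto horospheres when lifted to $T^1\tilde M$. A continuous invariant splitting $E^u=H\oplus F$ is \emph{dominated} if for some $C,c>0$,
\begin{equation}\label{domination}
\|Dg_t|_{H_v}\|\,\|(Dg_t|_{F_v})^{-1}\|\leq Ce^{-ct}\qquad(v\in T^1M,\ t\geq0).
\end{equation}
We call $H$ the \emph{slow} bundle and $F$ the \emph{fast} bundle, and we set $d=\dim H$. The complex, quaternionic and Cayley hyperbolic metrics have such a splitting, with
\[
(d,\dim F)=(n-2,1),\quad(n-4,3),\quad(8,7)
\]
respectively. After scaling, $Dg_t$ multiplies lengths by $e^t$ on $H$ and by $e^{2t}$ on $F$. The splitting persists for $C^2$-close metrics, and the $d$ smallest positive exponents of an ergodic measure are then those of $H$.

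We call a $g_t$-invariant probability measure \emph{admissible} if it is ergodic, has full support and has local product structure in the sense of \cite{B1}. Equilibrium states of H\"older potentials are admissible. They include the Liouville, Bowen--Margulis, harmonic and horizontal measures.

\begin{Thm}[Main Theorem]\label{main}
Let $(M,\mathbf g_0)$ be a closed locally symmetric manifold of nonconstant negative curvature. There is a $C^2$-neighbourhood $\mathcal U$ of $\mathbf g_0$, among smooth metrics, with the following property. If $\mathbf g\in\mathcal U$ and if the $d$ smallest positive Lyapunov exponents of one admissible measure coincide, then $(M,\mathbf g)$ is homothetic to $(M,\mathbf g_0)$.
\end{Thm}

Nothing is assumed about the fast exponents, nor about the common value of the slow ones. Since this value determines the scale of a locally symmetric metric, we obtain the first part of the next statement. The second part is the case $n=4$ of the theorem.

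\begin{Cor}
Question \ref{question} has a positive answer for $\mathbf g\in\mathcal U$. If $\mathbf g_0$ is complex hyperbolic of real dimension four, then for every $\mathbf g\in\mathcal U$ which is not locally symmetric, every admissible measure has simple Lyapunov spectrum.
\end{Cor}

Theorem 1.3 of \cite{B1} has the conclusion of Theorem \ref{main}, but it assumes in addition that $H$ is locally $C^1$-equivalent, on unstable leaves, to the slow bundle of $\mathbf g_0$. In the complex case, Theorem 1.4 of \cite{B1} assumes instead that $H$ is $C^{1+\alpha}$ along these leaves. In general $H$ is only H\"older continuous, and Butler asked there whether his assumption follows from the equality of the exponents. Theorem \ref{main} shows that it does in $\mathcal U$. We do not claim that $\mathcal U$ is as large as the explicit neighbourhoods of \cite{B1,B2}.

\smallskip

When $F$ is a line bundle, no model metric is needed. Recall that $Dg_t|_H$ is \emph{uniformly quasiconformal} if $\|Dg_t|_{H_v}\|\,\|(Dg_t|_{H_v})^{-1}\|$ is bounded in $v$ and $t$. By the work of Kanai \cite{Ka} and Yue \cite{Yue}, combined with \cite{BCG}, uniform quasiconformality on all of $E^u$ characterizes real hyperbolic manifolds. Here is a complex counterpart.

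\begin{Thm}\label{global}
Let $M$ be a closed, negatively curved manifold of dimension $n\geq4$, with a dominated splitting $E^u=H\oplus F$ such that $\dim F=1$ and $Dg_t|_H$ is uniformly quasiconformal. Assume that along one closed geodesic the fast exponent is less than three times the slow one. Then $M$ is homothetic to a complex hyperbolic manifold.
\end{Thm}

The last assumption is automatic if $-9<K\leq-1$.

\smallskip

The proof of Theorem \ref{main} passes from one measure to all closed geodesics, so that the following theorem can be applied.

\begin{Thm}[\cite{B2}, Theorem 1.1]\label{butler}
Let $X$ be a closed, negatively curved, locally symmetric manifold of dimension at least three, and let $Y$ be a closed, negatively curved manifold homotopy equivalent to $X$. If the Lyapunov spectrum of each periodic orbit of the geodesic flow of $Y$ is a positive multiple of the Lyapunov spectrum of $X$, then $Y$ is homothetic to $X$. The multiple may depend on the orbit.
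\end{Thm}

Theorem \ref{main} follows at once from Theorem \ref{butler} and the next result. Its complex case also follows from Corollary \ref{conformal}, Theorem \ref{global} and Mostow's theorem, independently of \cite{B2}.

\begin{Thm}\label{eigenvalues}
Under the assumptions of Theorem \ref{main}, let $p$ be a periodic point of period $l$. There is $\lambda>0$ such that all the eigenvalues of $Dg_l|_{H_p}$ have modulus $e^{\lambda}$ and all those of $Dg_l|_{F_p}$ have modulus $e^{2\lambda}$.
\end{Thm}

Let us describe the proof. We follow the strategy of Besson, Courtois and Hersonsky \cite{BCH}. They assume that the holonomy which the flow defines along a horosphere is the Riemannian parallel transport. They then use it to identify the horospheres attached to a closed geodesic with those of a Heintze group $\mathbb R\ltimes\mathbb R^{n-1}$ built from the return map. The cocompactness of $\pi_1(M)$ constrains the eigenvalues of this map, by a theorem of Xie \cite{Xie}, and a theorem of Butler concludes.

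In our setting the holonomy is only known to be conformal, and only on $H$. The model has to be a two-step nilpotent group. The holonomy provides the first layer of the coordinates, a submersion $\pi:W^u(p)\to H_p$, and the leaf is such a group when the slope of $H$ is a linear function of $\pi$. We measure the failure of linearity by a subspace $\cR^u\subset\Hom(H_p,F_p)$. The stable leaf gives in the same way a subspace $\cR^s\subset\Hom(F_p,H_p)$. The main step, Proposition \ref{key}, shows that every product of an element of $\cR^s$ and an element of $\cR^u$ is infinitesimally conformal. Since $\dim F<d$, we will deduce that all these products vanish. Each fast eigenvalue therefore appears in a nilpotent quotient of one of the two leaves. Finally, because $\pi_1(M)$ moves the centre of the horosphere, these quotients are generated by their first layer. This produces the ratio two.

The study of a H\"older invariant bundle modulo polynomials, in normal form coordinates, is inspired by the templates of Tsujii and Zhang \cite{TZ}. Our use of curves tangent to $H$ comes from Hamenst\"adt \cite{Ha} and Butler \cite{B1}, and Lemma \ref{rays} is in the spirit of Foulon \cite{Fo}.

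\smallskip

The paper is organized as follows. Section \ref{horospheres} fixes the setting and shows that the smoothness of $H$ spreads from one horosphere to all. Section \ref{holonomies} is devoted to the holonomies and to the conformal structure. In Section \ref{comparison} we compare the stable and unstable leaves of a periodic point. Theorem \ref{eigenvalues} is proved in Section \ref{return} and Theorem \ref{global} in Section \ref{carnot}. The Appendix contains two elementary estimates.

\section{Geometry of horospheres and dominated splittings}\label{horospheres}

\subsection{Horospheres}
We use the following classical facts; see \cite{HPS} and \cite[Section 2]{BCH}. The unstable leaves are dense in $T^1M$. They are smooth, and their \emph{plaques}, by which we mean balls of a fixed small radius, vary continuously in the $C^\infty$ topology. An object defined along the leaves is \emph{uniformly smooth} if, for every $k$, its $C^k$ norm on plaques is bounded. In $T^1\tilde M$, the forward endpoint identifies an unstable leaf with the complement in $\partial\tilde M$ of one point, the centre of the corresponding horosphere.

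Let $E^u=H\oplus F$ be a dominated splitting. Both bundles are H\"older continuous, and $F$ is uniformly smooth along unstable leaves. The differential $\omega$ of the contact form is an invariant pairing between $E^u$ and $E^s$. Let $H^s$ and $F^s$ be the annihilators in $E^s$ of $F$ and $H$ respectively. Then $E^s=H^s\oplus F^s$ is a dominated splitting for the reversed flow, with $H^s\simeq H^*$ and $F^s\simeq F^*$. Every statement below thus has a stable version.

\begin{Pro}\label{one-all}
If $H$ is smooth along the unstable leaf of one periodic point $p$, then it is uniformly smooth along all unstable leaves.
\end{Pro}
\begin{proof}
Write $H$ as a graph over the orthogonal complement of $F$ in $E^u$. Its slope is a bounded section $\chi$ of the uniformly smooth bundle $\Hom(E^u/F,F)$. The invariance of $H$ reads $\chi=(g_1)_*\chi+r$, where $r$ is uniformly smooth.

The backward orbit of any point of $\bigcup_tg_tW^u(p)$ enters a fixed compact neighbourhood of the orbit of $p$ in this weak leaf. Lemma \ref{contraction}, applied to the plaques along the orbit, bounds each $C^k$ norm of $\chi$ on all the plaques of the weak leaf. These plaques are dense, and the bounds pass to the limit.
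\end{proof}

\subsection{Nearly conformal bundles}\label{nearly}
We take $c$ in (\ref{domination}) smaller than the rate of expansion of $E^u$. For $E=H$ or $F$, let $a_E(v,t)$ be the logarithm of the Jacobian of $Dg_t|_{E_v}$, divided by $\dim E$. This is a H\"older cocycle, so it has bounded distortion. We say that $E$ is \emph{$\varepsilon$-conformal} if, for $t\geq0$, the singular values of $Dg_t|_{E_v}$ lie between
\[
C^{-1}e^{a_E(v,t)-\varepsilon t}\quad\text{and}\quad Ce^{a_E(v,t)+\varepsilon t}.
\]

We will use finitely many H\"older estimates. They concern the invariant bundles and foliations, and the limits (\ref{limit}) and (\ref{pi}) below. When $\varepsilon<c/10$, these are exponentially fast limits of maps whose H\"older constants grow at most exponentially. All the exponents involved can therefore be bounded below in terms of $c$ and $\sup_{|t|\leq1}\|Dg_t\|$. We fix $\beta\in(0,1)$, depending only on these quantities, which serves for all these estimates and their compositions. We call $E$ \emph{nearly conformal} if it is $\varepsilon$-conformal with $\varepsilon<\beta c/10$. Multiplicative constants are always allowed to depend on the metric.

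Let $\mathbf g_0$ be as in Theorem \ref{main}. If $\mathbf g$ is $C^2$-close to $\mathbf g_0$, the geodesic flows are $C^1$-close and the splittings are $C^0$-close. We can thus keep $c$ and $\beta$ fixed and choose $\mathcal U$ so small that, for $\mathbf g\in\mathcal U$,
\begin{enumerate}
\item[(U1)] $H$ and $F$ are nearly conformal;
\item[(U2)] on each periodic orbit, the ratio of any fast exponent to any slow exponent differs from $2$ by less than $\beta/4$.
\end{enumerate}
Both properties pass to finite covers of $M$.

\section{Holonomies of the slow bundle}\label{holonomies}
Throughout this section $H$ is nearly conformal, and we write $a=a_H$.

Let $E$ be $H$, or $F$ if it is nearly conformal, and let $I(v,w):E_v\to E_w$ be H\"older identifications between nearby fibres. For $w\in W^u(v)$, the \emph{unstable holonomy} is
\begin{equation}\label{limit}
\Pi^u(v,w)=\lim_{t\to+\infty}Dg_t\circ I(g_{-t}v,g_{-t}w)\circ Dg_{-t}.
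\end{equation}
The stable holonomy $\Pi^s(v,w)$, for $w\in W^s(v)$, is obtained by letting $t\to-\infty$. These limits exist and do not depend on $I$. They satisfy $\Pi(w,x)\Pi(v,w)=\Pi(v,x)$ and commute with the flow; see \cite[Proposition 4.2]{KS} and \cite[Section 2]{B1}. The bundles $F$ and $E^u/F\simeq H$ are uniformly smooth along $W^u$. For these we may take $I$ smooth along the leaves. The limit (\ref{limit}) then holds in every $C^k$, so that $\Pi^u$ is uniformly smooth.

The holonomy of $H$ integrates to a coordinate map.

\begin{Pro}\label{coordinates}
There are uniformly smooth submersions $\pi_v:W^u(v)\to H_v$, with $\pi_v(v)=0$, such that
\begin{enumerate}
\item $\pi_{g_tv}\circ g_t=Dg_t\circ\pi_v$;
\item at $w\in W^u(v)$, the differential $d\pi_v$ vanishes on $F_w$ and equals $\Pi^u(w,v)$ on $H_w$;
\item for all $w\in W^u(v)$ and $e\in H_v$, there is a $C^1$ curve $x:[0,\infty)\to W^u(v)$ tangent to $H$, with $x(0)=w$ and $\pi_v(x(\tau))=\pi_v(w)+\tau e$.
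\end{enumerate}
\end{Pro}
\begin{proof}
Let $\rho_v(w)$ be the $H_v$-component of $\exp_v^{-1}(w)$, for the Sasaki metric, and set
\begin{equation}\label{pi}
\pi_v=\lim_{t\to+\infty}Dg_t\circ\rho_{g_{-t}v}\circ g_{-t}.
\end{equation}
Put $a_t=a(g_{-t}v,t)$. On the plaque of $v$, all the derivatives of $g_{-t}$ are $O(e^{-a_t+\varepsilon t})$. For $0\leq s\leq1$, the map $Dg_s\circ\rho_{g_{-s}w}\circ g_{-s}-\rho_w$ vanishes to second order at $w$. Hence the terms of (\ref{pi}) at times $t$ and $t+s$ differ by $O(e^{-a_t+3\varepsilon t})$ in every $C^k$. The limit exists and satisfies (1). Differentiating it gives (2), by (\ref{domination}) on $F$ and by (\ref{limit}) on $H$.

By (2), $\pi_w$ and $\pi_v$ differ by an affine isomorphism. For (3) it is therefore enough, by concatenation, to construct $x$ on $[0,1]$ when $w=v$. If $e$ is smaller than a uniform constant, apply Peano's theorem to the continuous vector field $(d\pi_v|_H)^{-1}e$. In general, apply this to $Dg_{-t}e$ for large $t$, and use (1).
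\end{proof}

Let $W,W'$ be unstable leaves in $T^1\tilde M$, and let $h$ send a point of $W$ to the point of $W'$ with the same forward endpoint. It is defined except at one point at most. For $v$ in its domain there is a unique $T$ such that $h(v)\in W^s(g_Tv)$. We set
\[
D_Hh(v)=\Pi^s(g_Tv,h(v))\circ Dg_T:H_v\longrightarrow H_{h(v)},
\]
which depends continuously on $v$. The map $h$ need not be differentiable, but it is so along $H$; compare \cite{B1}.

\begin{Pro}\label{curves}
If $x$ is a $C^1$ curve tangent to $H$ in the domain of $h$, then $h\circ x$ is a $C^1$ curve with velocity $D_Hh\,(\dot x)$.
\end{Pro}
\begin{proof}
Let $v=x(0)$ and $w=h(v)$. Moving $W$ by the flow, we may assume that $w\in W^s(v)$. For small $\tau$, let $t$ be the first time at which $|\tau|e^{a(v,t)+\varepsilon t}$ equals a fixed small constant. By bounded distortion, $g_tx(\tau)$ lies in the plaque of $g_tv$, and $t\to\infty$ as $\tau\to0$. The distance between $g_tv$ and $g_tw$ is $O(e^{-ct})$, so H\"older continuity gives
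\[
\pi_{g_tw}\big(g_th(x(\tau))\big)=\Pi^s(g_tv,g_tw)\,\pi_{g_tv}\big(g_tx(\tau)\big)+O(e^{-\beta ct}).
\]
After applying $Dg_{-t}$ the error is $O(|\tau|e^{(2\varepsilon-\beta c)t})$. Thus
\begin{equation}\label{first-order}
\pi_w\big(h(x(\tau))\big)=\tau\,\Pi^s(v,w)\dot x(0)+o(\tau).
\end{equation}

Now join $g_tw$ to $g_th(x(\tau))$ by a path of bounded length in their leaf, and pull it back by $g_{-t}$. The resulting path has length $L=O(|\tau|e^{2\varepsilon t})$. The $F$-component of its velocity has integral $O(|\tau|e^{(2\varepsilon-c)t})$, and $H$ varies along it by $O(L^\beta)$. Both this integral and $L^{1+\beta}$ are $o(\tau)$. In a chart, $h(x(\tau))-w$ is therefore within $o(\tau)$ of $H_w$. With (\ref{first-order}), this gives the derivative at $\tau=0$.
\end{proof}

\begin{Def}
Let $p$ be a periodic point. A \emph{homoclinic holonomy} is a map
\[
S=\Pi^s(g_Tz,p)\circ Dg_T\circ\Pi^u(p,z),\qquad z\in W^u(p),\quad g_Tz\in W^s(p).
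\]
These maps generate a group $G_p$. It acts on $H_p$, and also on $F_p$ when $F$ is nearly conformal.
\end{Def}

The next lemma is where the fundamental group comes in.

\begin{Lem}\label{rays}
Let $V\subset H_p$ be a nonzero $G_p$-invariant subspace, extended along $W^u(p)$ by $\Pi^u$. A continuous function on $W^u(p)$ which is constant along the $C^1$ curves tangent to $V$ is constant. In particular, $G_p$ acts irreducibly on $H_p$.
\end{Lem}
\begin{proof}
Extend $V$ to the weak unstable leaf of $p$ by the flow, and to its weak stable leaf by $\Pi^s$ and the flow. By invariance, the extensions are well defined and agree at the homoclinic points.

Let $W$ be a lift of $W^u(p)$, with centre $\xi$. Choose $\gamma\in\pi_1(M)$ with $\gamma\xi\neq\xi$, and consider the map $h$ from $\gamma W$ to $W$. Then $D_Hh$ preserves $V$ at every point which projects into the weak stable leaf of $p$. These points are dense, so $D_Hh$ preserves $V$ everywhere.

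Let $\eta\in\partial\tilde M\setminus\{\xi,\gamma\xi\}$ and $0\neq e\in V$. Proposition \ref{coordinates}(3) gives two curves in $\gamma W$, issuing from $\eta$, in the directions $e$ and $-e$. Both are tangent to $V$. Both leave every compact set, and so converge to $\gamma\xi$. They meet only at $\eta$, hence one of them avoids $\xi$. By Proposition \ref{curves}, this one is a curve of $W$ tangent to $V$. The function thus takes the same value at $\eta$ and at $\gamma\xi$, and it is constant.

If $V$ were proper, a nonzero linear form $\ell$ vanishing on $V$ would give a nonconstant such function $\ell\circ\pi_p$.
\end{proof}

\begin{Cor}\label{conformal}
Assume that the Lyapunov exponents of $H$ coincide for one admissible measure. Then, after passing to a finite cover of $M$, the bundle $H$ carries a continuous invariant conformal structure.
\end{Cor}
\begin{proof}
We use the continuous amenable reduction of \cite{KS}, in the form given in \cite[Section 2.2]{B1}: if a fiber bunched H\"older cocycle over the geodesic flow has a single exponent for an admissible measure, then on a finite cover of $T^1M$ it preserves a continuous, holonomy invariant flag, together with a continuous conformal structure on each successive quotient.

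The cocycle $Dg_t|_H$ is fiber bunched because $2\varepsilon<\beta c$. Since $n\geq3$, the cover is the unit tangent bundle of a finite cover of $M$. By Lemma \ref{rays}, applied to this cover, the flag is trivial.
\end{proof}

When $H$ carries such a structure, formula (\ref{limit}) shows that $\Pi^u$ and $\Pi^s$ are conformal. Hence so is $D_Hh$. On each unstable leaf, the quadratic form
\begin{equation}\label{form}
Q=|d\pi_v|^2
\end{equation}
is then uniformly smooth, has kernel $F$, and induces the given conformal class on $H$. Up to a constant factor, it depends only on the leaf and is preserved by the flow. We give $H^s$ the dual conformal structure.

\section{The two horospheres of a closed geodesic}\label{comparison}
In this section $H$ carries a continuous invariant conformal structure, and $p$ is a periodic point. The derivative of the return map is a similarity $A$ of $H_p$, of ratio $e^\lambda$, and a linear map $B$ of $F_p$. Write the moduli of the eigenvalues of $B$ as $e^{(1+\theta)\lambda}$, and let $\theta_-\leq\theta_+$ be the extreme values of $\theta$. We assume that
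\begin{equation}\label{narrow}
\theta_+<2m,\qquad\text{where }m=\min(1,\theta_-)>0.
\end{equation}
This holds at every periodic point under (U2). When $\dim F=1$, it says that the fast exponent is less than three times the slow one.

\subsection{Normal coordinates}
Let $\Sigma$ be a transversal to the flow at $p$, and let $f$ be the return map. It preserves the symplectic form $\omega|_\Sigma$. We project plaques and bundles to $\Sigma$ along the flow, keeping their names. The stable and unstable plaques are Lagrangian.

By Sternberg's theorem \cite{St}, there are smooth coordinates $u=(u_1,u_2)\in H_p\times F_p$ on $W^u(p)$, tangent to the identity, in which the return map is polynomial and has only resonant terms. Since $1+\theta_+<\min(3,2+\theta_-)$, it has the form
\begin{equation}\label{normal-form}
f_0(u_1,u_2)=(Au_1,\;Bu_2+P(u_1)).
\end{equation}
Here $P$ is quadratic, with values in the sum of the generalized eigenspaces of modulus $e^{2\lambda}$. Formula (\ref{pi}) gives $\pi_p=u_1$. Therefore $F=\{du_1=0\}$ and
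\[
H=\{du_2=\alpha(u)\,du_1\},
\]
where $\alpha:W^u(p)\to\Hom(H_p,F_p)$ is continuous and $\alpha(0)=0$. With $\mathsf D\mathsf a=B\mathsf aA^{-1}$, the invariance of $H$ reads
\begin{equation}\label{slope}
\alpha(f_0(u))=\mathsf D\alpha(u)+dP(u_1)A^{-1}.
\end{equation}

\begin{Def}
The \emph{unstable defect} $\cR^u\subset\Hom(H_p,F_p)$ is the space of all finite sums $\sum_id_i\,\alpha(z^i)$, where $z^i\in W^u(p)$, $\sum_id_i=0$ and $\sum_id_iz^i_1=0$.
\end{Def}

Thus $\cR^u$ is the smallest subspace modulo which $\alpha$ is a linear function of $u_1$. By (\ref{slope}), moving the points $z^i$ by $f_0$ amounts to applying $\mathsf D$ to the sum. So $\cR^u$ is $\mathsf D$-invariant, and the points may be taken in any given neighbourhood of $p$.

In the same way, $W^s(p)$ has normal coordinates $y=(y_1,y_2)\in H_p^*\times F_p^*$, in which $H^s$ has a slope $\alpha^s(y)$. The \emph{stable defect} $\cR^s\subset\Hom(F_p,H_p)$ consists of the transposes of the corresponding sums.

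\begin{Lem}\label{bracket}
Let $F'\subset F_p$ be the span of the images of the elements of $\cR^u$, and let $F''$ be the intersection of the kernels of the elements of $\cR^s$. These subspaces are $B$-invariant, and all the eigenvalues of $B$ on $F_p/F'$ and on $F''$ have modulus $e^{2\lambda}$.
\end{Lem}
\begin{proof}
The invariance of $F'$ follows from that of $\cR^u$. Modulo $F'$ we have $\alpha(u)e=\bar\alpha(u_1,e)$, for a bilinear map $\bar\alpha$. Put
\begin{equation}\label{def-bracket}
[e,e']=\bar\alpha(e,e')-\bar\alpha(e',e)\in F_p/F'.
\end{equation}
Since $dP(e)e'$ is symmetric in $e,e'$, equation (\ref{slope}) gives $[Ae,Ae']=B[e,e']$. It remains to see that the brackets span $F_p/F'$. If a linear form $\ell$ on this space vanishes on them, then $\ell\circ\bar\alpha$ is symmetric, and the function
\[
\ell(u_2)-\tfrac12\ell(\bar\alpha(u_1,u_1))
\]
is constant along the curves tangent to $H$. By Lemma \ref{rays}, $\ell=0$.

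For the reversed flow, the quotient which plays the role of $F_p/F'$ is the dual of $F''$. This gives the statement on $F''$.
\end{proof}

\subsection{The product of the defects}
Let $\mathfrak{co}(H_p)$ be the space of sums of a scalar and a skew-symmetric endomorphism. The main result of this section is the following.

\begin{Pro}\label{key}
If $\mathsf a\in\cR^u$ and $\mathsf b\in\cR^s$, then $\mathsf b\mathsf a\in\mathfrak{co}(H_p)$.
\end{Pro}

To prove it, we let unstable plaques accumulate on $W^u(p)$ and expand the forms (\ref{form}) which they carry. Extend $u$ to Darboux coordinates $(u,s)$ on $\Sigma$, in which the local unstable and stable leaves of $p$ are $\{s=0\}$ and $\{u=0\}$. On the latter, $s=y+O(|y|^2)$. Fix a small closed ball $\mathcal B$ in the $u$-space which $f_0^{-1}$ maps into its interior.

For a sequence $T_j$ of smooth tensor fields on $\mathcal B$, we write $T_j=\cO(\kappa)$ if
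\[
\|T_j\|_{C^k}=O(e^{-\kappa'\lambda j})\qquad\text{for every $k$ and every }\kappa'<\kappa.
\]
We use the same notation for sequences of vectors. In particular, $\cO(1)$ denotes exponential decay.

Split $u_2$ according to the moduli of the eigenvalues of $B$. Give $u_1,du_1$ the degree $1$, and each component of $u_2,du_2$ the corresponding degree $1+\theta$. On covariant tensors we consider the operators
\[
\cL_\nu=e^{\nu\lambda}(f_0^{-1})^*,\qquad\nu=0,1,2.
\]
The \emph{weight} of a monomial, for $\cL_\nu$, is its degree minus $\nu$. Lemma \ref{weights} of the Appendix says that if $T_{j+1}=\cL_\nu T_j+\cO(\kappa)$, then $T_j$ is equal, up to $\cO(\kappa)$, to the sum of its Taylor monomials of weight less than $\kappa$.

Let $y\in W^s(p)$ be close to $p$. The unstable plaque through $f^jy$ is a graph $s=\sigma_j(u)$ over $\mathcal B$, and we regard $\sigma_j$ as a $1$-form. In the coordinates $u$, the map $f^{-1}$ from one plaque to the preceding one is a map $\varphi_j:\mathcal B\to\mathcal B$. We normalize the forms (\ref{form}) on these plaques so that
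\[
Q_{j+1}=e^{2\lambda}\varphi_j^*Q_j.
\]
The ratio of the conformal factors of $Df^j|_H$ at $y$ and at $p$ has a positive limit, by H\"older continuity. Scaling $Q_0$, we may thus assume that $Q_j$ converges to $Q_\infty=|du_1|^2$. The sequences $\sigma_j$ and $Q_j$ are bounded in every $C^k$.

\begin{Lem}\label{single}
We have $\sigma_j=\cO(1)$, $\varphi_j-f_0^{-1}=\cO(1)$ and $Q_j-Q_\infty=\cO(m)$. The restriction of $(Q_j-Q_\infty)(0)$ to $H_p$ is $\cO(1)$. Moreover,
\begin{equation}\label{recursions}
\sigma_{j+1}=\cL_0\sigma_j+\cO(2),\qquad Q_{j+1}=\cL_2Q_j+\mathcal K\sigma_j+\cO(1+m),
\end{equation}
where $\mathcal K$ is a linear operator, bounded from $C^{k+1}$ to $C^k$ and independent of $y$.
\end{Lem}
\begin{proof}
By hyperbolicity and interpolation, $\sigma_j=\cO(\kappa)$ for some $\kappa>0$. Since $f$ is symplectic, its derivative acts on the normal bundle of $\{s=0\}$ by the inverse transpose of $Df_0$. Taylor's formula therefore gives $\sigma_{j+1}=\cL_0\sigma_j+\cO(2\kappa)$. All the weights of $1$-forms are at least $1$, so $\sigma_j=\cO(\min(2\kappa,1))$. After finitely many steps we get $\sigma_j=\cO(1)$ and the first recursion.

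The map $\varphi_j$ is the inverse of the $u$-component of $u\mapsto f(u,\sigma_j(u))$. Hence $\varphi_j-f_0^{-1}$ is a fixed linear expression in $\sigma_j$, up to $\cO(2)$. It follows that $T_j=Q_j-Q_\infty$ satisfies $T_{j+1}=\cL_2T_j+\cO(1)$. The only monomials of weight less than $m$ are the constant forms in $du_1$. On these $\cL_2$ is an isometry. This part of $T_j$ tends to zero, so it is bounded by the tail of the series of errors, and is $\cO(1)$. Therefore $T_j=\cO(m)$. The second recursion follows by expanding $\varphi_j^*(Q_\infty+T_j)$.
\end{proof}

Now let $\mathsf b\in\cR^s$. Write $\mathsf b^*=\sum_ic_i\alpha^s(y^i)$, with $y^i$ close to $p$, $\sum_ic_i=0$ and $\sum_ic_iy^i_1=0$. Let $\sigma^i_j,Q^i_j$ be the sequences attached to $y^i$, and put
\[
\bar\sigma_j=\sum_ic_i\sigma^i_j,\qquad\bar Q_j=\sum_ic_iQ^i_j.
\]

\begin{Lem}\label{combination}
We have $\bar\sigma_j=\cO(1+m)$ and
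\[
\bar Q_j=\langle du_1,R_j(u_1)du_1\rangle+2\langle du_1,A^j\mathsf bB^{-j}du_2\rangle+\cO(2m),
\]
where $R_j$ is a symmetric matrix which is an affine function of $u_1$.
\end{Lem}
\begin{proof}
By the normal form on $W^s(p)$, the first component of $\sum_ic_if^jy^i$ vanishes and the second one is $\cO(1+m)$. Since $s=y+O(|y|^2)$, we get $\bar\sigma_j(0)=\cO(1+m)$. The only $1$-forms of weight less than $1+m$ are constant. So (\ref{recursions}) gives first $\bar\sigma_j=\cO(1+m)$, and then
\[
\bar Q_{j+1}=\cL_2\bar Q_j+\cO(1+m).
\]
Note that $2m\leq1+m$. A monomial of weight less than $2m$ is either of type $du_1du_1$, with a coefficient affine in $u_1$, or of type $du_1du_2$, with a constant coefficient. It remains to compute the mixed coefficient at $u=0$.

At the point $f^jy^i$, write $F=\{du_1+\zeta\,du_2=0\}$. Then $Q^i_j(0)$ is a quadratic form in $du_1+\zeta\,du_2$. By Lemma \ref{single}, its matrix is $\mathrm{Id}+\cO(1)$ and $\zeta=\cO(m)$. Its mixed coefficient is thus $\zeta+\cO(1+m)$.

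On the other hand, $H^s$ is the annihilator of $F$, so $\zeta^*$ is the slope of $H^s$ in the coordinates $s$. Passing from $s$ to $y$, we find
\[
\zeta^*=\alpha^s(f^jy^i)+\Lambda(f^jy^i)+\cO(1+m),
\]
where the linear map $\Lambda$ comes from the second derivative of the change of coordinates. In the sum over $i$, the terms $\Lambda$ contribute $\cO(1+m)$. By the stable version of (\ref{slope}), the terms $\alpha^s$ contribute exactly $(A^j\mathsf bB^{-j})^*$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Fix $z$ in the interior of $\mathcal B$, and let $Y$ be the stable plaque through $(z,0)$. The form $\omega$ identifies $T^*Y$ with $T\Sigma/TY$. The differentials of the orthonormal components of the stable version of $\pi$ therefore give $d$ smooth sections of $T\Sigma/TY$ along $Y$. At each point of $Y$, their lifts to $E^u$ form a conformal frame of $H$.

Consider an unstable plaque $s=\sigma(u)$ close to $\{s=0\}$. It meets $Y$ at a point with first coordinate $u(\sigma)$. In the coordinates $u$, the above frame at this point is a matrix $e(\sigma)$. Since $Y$ and the sections are smooth,
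\[
u(\sigma)=z+u'(\sigma)+O(\|\sigma\|_{C^2}^2),\qquad e(\sigma)=e_0+e'(\sigma)+O(\|\sigma\|_{C^2}^2),
\]
where $u'$ and $e'$ are linear in the $1$-jet of $\sigma$ at $z$. We may normalize the frame so that $e_0=(\mathrm{Id},\alpha(z))$.

Let $\tf$ denote the trace-free symmetric part of a matrix. The form $Q^i_j$ induces the conformal structure of $H$, so we have the exact identity
\[
\tf\Big(e(\sigma^i_j)^*\,Q^i_j\big(u(\sigma^i_j)\big)\,e(\sigma^i_j)\Big)=0.
\]
By Lemma \ref{single}, it expands as
\[
\tf\big(e_0^*(Q^i_j-Q_\infty)(z)e_0\big)+\mathcal K_z\sigma^i_j=\cO(1+m),
\]
where $\mathcal K_z$ is linear in the $1$-jet at $z$ and independent of $i$ and $j$. Multiply by $c_i$ and sum. Lemma \ref{combination} yields
\[
\tf\big(R_j(z_1)+2A^j\mathsf bB^{-j}\alpha(z)\big)=\cO(2m).
\]

Now write $\mathsf a=\sum_id_i\alpha(z^i)$ as in the definition of $\cR^u$, and combine these relations at the points $z^i$. The affine terms cancel, and
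\[
\tf(A^j\mathsf bB^{-j}\mathsf a)=\cO(2m).
\]
The left-hand side is an exponential polynomial in $j$, whose bases have modulus at least $e^{-\theta_+\lambda}$. By (\ref{narrow}) it vanishes identically. We conclude by taking $j=0$.
\end{proof}

\section{The eigenvalues of the return map}\label{return}
In this section we prove Theorem \ref{eigenvalues}, and hence Theorem \ref{main}. We assume (U1) and (U2). The conclusion is unaffected by finite covers, so by Corollary \ref{conformal} we may assume that $H$ has an invariant conformal structure. Section \ref{comparison} then applies at every periodic point $p$, and we keep its notation.

\begin{Lem}\label{invariance}
The defect $\cR^u$ is invariant under the action of $G_p$ on $\Hom(H_p,F_p)$.
\end{Lem}
\begin{proof}
Let $S$ be the homoclinic holonomy defined by $z$ and $y=g_Tz$. As $\cR^u$ is $\mathsf D$-invariant, we may assume that $y$ is close to $p$. On the unstable plaque through $f^jy$, write $H$ as a graph over $\{du_2=0\}$ with values in $F$. Trivialize $E^u/F$ and $F$ on this plaque by $\Pi^u$, and carry their fibres at $f^jy$ to $p$ by $\Pi^s$. The slope of $H$ becomes a map $\alpha_j:\mathcal B\to\Hom(H_p,F_p)$.

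In these frames the derivative of the return map is constant, equal to $(A,B)$. Hence
\[
\alpha_{j+1}=\mathsf D(\alpha_j\circ\varphi_j)+r_j,
\]
where $r_j$ compares two smooth complements of $F$ and is bounded in every $C^k$. On $W^u(p)$ the same construction gives $\alpha$, and a term $r$ which is linear in $u_1$, by (\ref{slope}). H\"older continuity shows that $\|\alpha_j-\alpha\|_{C^0}=\cO(\beta)$. With interpolation, it also shows that $r_j-r=\cO(\beta)$.

The first plaque lies in $g_TW^u(p)$, and its trivialization differs by $S$ from that of $W^u(p)$. So $\alpha_0$ is smooth modulo $S\cR^u$. Let $\ell$ be a linear form vanishing on $S\cR^u$, and put
\[
\chi_j=e^{\lambda j}\,\ell(\mathsf D^{-j}\alpha_j).
\]
These functions are smooth. With $\delta=\beta/4$, property (U2) gives $e^{\lambda j}\mathsf D^{-j}=\cO(-\delta)$. By Lemma \ref{contraction}, $\chi_j=\cO(-\delta)$. Since $\varphi_j-f_0^{-1}=\cO(1)$, we obtain
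\[
\chi_{j+1}=\cL_1\chi_j+(\text{a linear function of }u_1)+\cO(\beta-\delta).
\]
Remove from $\chi_j$ its Taylor monomials of degree at most one. This operation commutes with $\cL_1$, and the remaining monomials have weight at least $1-\delta$. By Lemma \ref{weights}, $\chi_j$ is an affine function of $u_1$, up to $\cO(\beta-\delta)$.

For $\mathsf a=\sum_id_i\alpha(z^i)\in\cR^u$, with $z^i\in\mathcal B$, it follows that
\[
e^{\lambda j}\ell(\mathsf D^{-j}\mathsf a)=\sum_id_i\chi_j(z^i)+\cO(\beta-\delta)=\cO(\beta-\delta).
\]
The left-hand side is an exponential polynomial whose bases have modulus at least $e^{-\delta\lambda}$. Since $\delta<\beta-\delta$, it vanishes, and $\ell(\mathsf a)=0$. Thus $\cR^u\subset S\cR^u$, and the two spaces have the same dimension.
\end{proof}

The next lemma uses a standard semistability argument from linear algebra.

\begin{Lem}\label{zero}
If $\mathsf a\in\cR^u$ and $\mathsf b\in\cR^s$, then $\mathsf b\mathsf a=0$.
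\end{Lem}
\begin{proof}
For a subspace $V\subset H_p$, let $\cR^uV$ be the span of its images under the elements of $\cR^u$. Thus $\cR^uH_p=F'$. Put $d'=\dim F'$, so that $d'<d$, and
\[
\psi(V)=\dim\cR^uV-\frac{d'}{d}\dim V.
\]
We have $\psi(V+V')+\psi(V\cap V')\leq\psi(V)+\psi(V')$. The subspaces which minimize $\psi$ are therefore stable under sums. The largest of them is $G_p$-invariant by Lemma \ref{invariance}, so it is $0$ or $H_p$ by Lemma \ref{rays}. As $\psi$ vanishes on both, $\psi\geq0$.

Fix $\mathsf b\in\cR^s$. Each product $\mathsf b\mathsf a$ lies in $\mathfrak{co}(H_p)$ and is not invertible, hence it is skew-symmetric. Let $k=\dim\mathsf bF'$ and $V=(\mathsf bF')^\perp$. For $e\in V$ and $e'\in H_p$,
\[
\langle\mathsf b\mathsf ae,e'\rangle=-\langle e,\mathsf b\mathsf ae'\rangle=0.
\]
So $\cR^uV\subset F'\cap\ker\mathsf b$, and
\[
0\leq\psi(V)\leq(d'-k)-\frac{d'}{d}(d-k)=-k\Big(1-\frac{d'}{d}\Big).
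\]
Therefore $k=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{eigenvalues}]
The eigenvalues of the similarity $A$ have modulus $e^\lambda$. By Lemma \ref{zero}, $F'\subset F''$. Every eigenvalue of $B$ thus appears on $F''$ or on $F_p/F'$, and has modulus $e^{2\lambda}$ by Lemma \ref{bracket}.
\end{proof}

\section{An isometry between a horosphere and a Carnot group}\label{carnot}
We now prove Theorem \ref{global}. A two-step Carnot group is a simply connected Lie group $N$ whose Lie algebra is $\mathfrak n_1\oplus\mathfrak n_2$, with $\mathfrak n_2=[\mathfrak n_1,\mathfrak n_1]$ central and nonzero. A scalar product on $\mathfrak n_1$ defines a left invariant Carnot--Carath\'eodory distance. The following result takes the place of the theorem of Xie used in \cite{BCH}.

\begin{Thm}[Capogna--Cowling \cite{CC}, Cowling--Ottazzi \cite{CO}]\label{liouville}
A $1$-quasiconformal homeomorphism between connected open subsets of $N$ is smooth. Either it is the restriction of a similarity of $N$, or $N\cup\{\infty\}$ is the boundary of a rank one symmetric space and the map is induced by an isometry of that space.
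\end{Thm}

\begin{proof}[Proof of Theorem \ref{global}]
The bundle $H$ is $0$-conformal, and its Liouville exponents coincide. By Corollary \ref{conformal}, we may assume that it has an invariant conformal structure. Let $p$ lie on the given closed geodesic, so that (\ref{narrow}) holds.

\smallskip
\noindent{\bf One horosphere.}
Since $d\geq2$, no element of $\mathfrak{co}(H_p)$ has rank one. As $F_p$ is a line, Proposition \ref{key} shows that $\cR^u=0$ or $\cR^s=0$. Reversing time if necessary, we assume that $\cR^u=0$. Then $\alpha$ is linear in $u_1$. For an orthonormal basis $(e_i)$ of $H_p$, the vector fields
\[
X_i=(e_i,\alpha(u)e_i),\qquad Z=\partial_{u_2}
\]
are complete and form a frame of $W^u(p)$. The field $Z$ commutes with all of them, and the brackets $[X_i,X_k]$ are given by (\ref{def-bracket}). By the proof of Lemma \ref{bracket}, they do not all vanish. Thus $W^u(p)$, with the metric $Q$ on $H$, is isometric to a two-step Carnot group $N$. The same is true of every leaf $g_tW^u(p)$.

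By Proposition \ref{curves}, the map $h$ between lifts of two such leaves multiplies the speed of the curves tangent to $H$ by a continuous positive function. So does its inverse. It is therefore $1$-quasiconformal. When the two leaves have different centres, $h$ tends to infinity at a point of $N$, and is not a similarity. By Theorem \ref{liouville}, $N\cup\{\infty\}$ is the boundary of a rank one symmetric space, and all these maps belong to its isometry group $L$.

\smallskip
\noindent{\bf All horospheres.}
Let $v\in\bigcup_tg_tW^u(p)$. Push the fields $X_i$ to $W^u(v)$, and multiply them by a common constant so that they have unit length at $v$, for a fixed continuous metric in the conformal class of $H$. Define $Z$ on this leaf by the same combination of brackets as on $W^u(p)$. By Propositions \ref{one-all} and \ref{coordinates}, these fields are bounded in every $C^k$ near $v$, uniformly in $v$.

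We claim that the frame $(X_i,Z)$ is uniformly nondegenerate at $v$. Otherwise, passing to a limit, we find a point $w$ and smooth fields on $W^u(w)$ which satisfy the same bracket relations and are dependent at $w$, the $X_i$ being a frame of $H$. The orbit of $w$ under this Lie algebra is an immersed submanifold of positive codimension. It contains all the piecewise $C^1$ curves from $w$ which are tangent to $H$. But such curves fill a neighbourhood of $w$, by Proposition \ref{curves} and the corresponding property of $N$. This proves the claim.

The isometries $W^u(v)\to N$ which send $v$ to the identity and these frames to the standard one are thus uniformly smooth charts near $v$. In these charts, the maps $h$ between nearby plaques are elements of $L$. They are equicontinuous, together with their inverses, on a ball of fixed size. An unbounded sequence in $L$ has a subsequence which converges to a constant outside one point, so these elements remain in a compact set. The maps $h$ between nearby plaques of $\bigcup_tg_tW^u(p)$ are therefore uniformly smooth. By density, this holds for all unstable plaques.

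\smallskip
\noindent{\bf Conclusion.}
The local projection onto an unstable plaque, along the weak stable foliation, is constant on weak stable leaves and is a uniformly smooth diffeomorphism on unstable plaques. By Journ\'e's lemma \cite{J}, it is a $C^\infty$ submersion. So the weak stable bundle is smooth, and so is its intersection $E^s$ with the contact distribution. The flip $v\mapsto-v$ shows that $E^u$ is smooth.

By Benoist--Foulon--Labourie \cite{BFL}, a geodesic flow in negative curvature with $C^\infty$ stable and unstable bundles is smoothly conjugate to that of a locally symmetric manifold. By Besson--Courtois--Gallot \cite{BCG}, in dimension at least three the two metrics are then homothetic. Since $\dim F=1$, the metric is complex hyperbolic.
\end{proof}

\section{Appendix}
We prove here the two estimates on linear recursions that were used above. In both, $\mathcal B$ is a closed ball.

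\subsection{Bounds on derivatives}
\begin{Lem}\label{contraction}
Let $\varphi_j:\mathcal B\to\mathcal B$ and matrix valued functions $L_j$ be bounded in every $C^k$, uniformly in $j$. Assume that every composition $\varphi_j\circ\dots\circ\varphi_{j+l-1}$ has derivative at most $Ce^{-cl}$. Let $\chi_0$ be smooth, and let
\[
\chi_{j+1}=L_j(\chi_j\circ\varphi_j)+r_j.
\]
If $b\geq0$ and $\|\chi_j\|_{C^0}+\|r_j\|_{C^k}\leq C_ke^{bj}$ for all $j,k$, then $\|\chi_j\|_{C^k}\leq C_k'e^{bj}$. The constants depend only on the given bounds and on the norms of $\chi_0$.
\end{Lem}
\begin{proof}
Let $\Lambda$ bound the $C^0$ norms of the $L_j$. The chain rule gives
\[
\|\chi_{j+l}\|_{C^k}\leq C_k''(\Lambda e^{-kc})^l\|\chi_j\|_{C^k}+C_{k,l}\big(\|\chi_j\|_{C^{k-1}}+e^{bj}\big).
\]
For $k$ so large that $\Lambda e^{-kc}<1$, choose $l$ which makes the first coefficient at most $1/4$. By interpolation,
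\[
C_{k,l}\|\chi_j\|_{C^{k-1}}\leq\tfrac14\|\chi_j\|_{C^k}+C\|\chi_j\|_{C^0}.
\]
Hence $\|\chi_{j+l}\|_{C^k}\leq\frac12\|\chi_j\|_{C^k}+Ce^{bj}$, and we conclude by induction on $j$. The case of small $k$ follows.
\end{proof}

\subsection{Weights}
We use the notation of Section \ref{comparison}.

\begin{Lem}\label{weights}
Let $T^{<\kappa}$ be the sum of the Taylor monomials of $T$ at $0$ whose weight is less than $\kappa$. If $T_{j+1}=\cL_\nu T_j+\cO(\kappa)$, then $T_j=T_j^{<\kappa}+\cO(\kappa)$.
\end{Lem}
\begin{proof}
The map (\ref{normal-form}) is homogeneous for our degrees. Thus $\cL_\nu$ commutes with the projection $T\mapsto T^{<\kappa}$. It preserves the finite dimensional space of polynomial tensors of each weight $w$, where its eigenvalues have modulus $e^{-w\lambda}$.

Suppose that $T^{<\kappa}=0$. Write $T$ as a polynomial with weights at least $\kappa$, plus a tensor which vanishes at $0$ to a high order. Since $f_0^{-l}=\cO(1)$ as $l\to\infty$, both parts satisfy
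\[
\|\cL_\nu^lT\|_{C^k}\leq Ce^{-\kappa'\lambda l}\|T\|_{C^{k'}}
\]
for every $\kappa'<\kappa$, with $k'$ depending only on $k$ and $\kappa$. Apply this to the initial term and to each error in the recursion satisfied by $T_j-T_j^{<\kappa}$, and sum.
\end{proof}

\end{document}
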